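\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\jap}[1]{\langle #1\rangle}
\newcommand{\norm}[1]{\Vert #1\Vert}
\newcommand{\Norm}[1]{\big\Vert #1\big\Vert}
\newcommand{\out}{\mathrm{out}}
\DeclareMathOperator{\dist}{dist}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

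\begin{document}

\title[Global dynamics under random perturbations of infinite mass]{Global dynamics and stability of solitary waves for NLS under random perturbations of infinite mass}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the cubic and quintic Schr\"odinger equations on $\R^3$, possibly with a short-range potential, when a smooth initial datum is perturbed by a spatially localized Gaussian field of regularity $s$. For a nonlinearity of degree $p$ we obtain global results for every $s>-1/(p-1)$. This is the whole subcritical range of the probabilistic scaling, and it contains perturbations of infinite mass. In the defocusing case without potential, the solution is almost surely global and scatters, with no smallness or symmetry assumption. Every variationally stable family of solitary waves, whatever its size, remains stable for all times with high probability, and no spectral information is required. The small ground states created by a potential remain asymptotically stable. The proofs show that, after a short time, the solution is the sum of a decaying free wave and a function of finite energy. To cross the initial layer we estimate Picard iterates of arbitrary order without diagrams. The tools are a martingale decomposition, the Gaussian Poincar\'e inequality, and vector fields acting jointly on space and on the random phases.
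\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper is about the long-time behavior of the Schr\"odinger equation on $\R^3$,
\begin{equation}\label{nls}\tag{NLS}
\begin{cases}
i\partial_tu+\Delta u=F(u):=Vu+\mu|u|^2u+\nu|u|^4u,\\
u|_{t=0}=\psi_0+\epsilon\eta,
\end{cases}
\end{equation}
when $\eta$ is a very rough random field. The potential $V\in\mathcal S(\R^3)$ is real, $\mu\in\R$, $\nu\geq0$, $\psi_0\in\mathcal S(\R^3)$ and $0\le\epsilon\le1$. We set $p=3$ if $\nu=0$, and $p=5$ otherwise. Smooth solutions conserve the mass and the energy
\[
\mathcal M(u)=\int|u|^2dx,\qquad
\mathcal E(u)=\int\frac12|\nabla u|^2+\frac12V|u|^2+\frac\mu4|u|^4+\frac\nu6|u|^6\,dx .
\]
The scaling-critical Sobolev exponent is $1/2$ for $p=3$ and $1$ for $p=5$. Camps \cite{Camps} proved that the small ground states of the cubic equation are asymptotically stable under random perturbations of regularity $s>1/4$. Three questions arise from that work. How rough may the perturbation be? What happens to large solitary waves? What happens to large data? We address them for localized Gaussian fields
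\begin{equation}\label{eta}
\eta=\sum_{k\in\Z^3}g_k\,e^{ik\cdot x}\varphi_k(x),\qquad
\sup_k\ \jap k^{\frac32+s}\norm{x^\alpha\partial^\beta\varphi_k}_{L^2}<\infty\quad\text{for all }\alpha,\beta .
\end{equation}
The $g_k$ are independent standard complex Gaussian variables on a probability space $(\Omega,\mathbf P)$, and the $\varphi_k$ are deterministic.

There are two basic examples. The first is the unit-scale Wiener randomization $\sum_kg_k\psi(D-k)f$, with $\psi\in C_c^\infty$, of any $f$ such that $|\partial^\alpha\widehat f(\xi)|\le C_\alpha\jap\xi^{-3/2-s}$ for all $\alpha$. The second is
\begin{equation}\label{model}
\eta=\chi(x)\sum_{k}g_k\jap k^{-\frac32-s}e^{ik\cdot x},\qquad 0\neq\chi\in\mathcal S(\R^3).
\end{equation}
The field \eqref{model} almost surely lies in $\HH^{s'}$ for all $s'<s$, but not in $\HH^s$. Its mass is therefore infinite when $s\le0$. Throughout the paper we assume
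\begin{equation}\label{range}
s>-\frac1{p-1}.
\end{equation}

\subsection{Main results}
Let $\eta_N$ be the sum \eqref{eta} restricted to $|k|\le N$, and let $u_N$ be the Schwartz solution with datum $\psi_0+\epsilon\eta_N$. We say that \emph{\eqref{nls} has the global solution $u$} at a point of $\Omega$ if two conditions hold.
\begin{itemize}
\item For every $T'>0$, the functions $u_N$ are defined on $[0,T']$ for large $N$, and they converge to $u$ in $C([0,T'];\HH^{-1/2})$.
\item $F(u_N)\to F(u)$ in $L^1_{loc}((0,\infty)\times\R^3)$.
\end{itemize}
Such a $u$ is unique, takes the prescribed datum and solves the equation in the sense of distributions. Negative times are obtained by complex conjugation.

Our first result concerns data of arbitrary size.

\begin{theorem}[Large data]\label{thm-large}
Assume \eqref{range}, and let $\epsilon=1$.
\begin{enumerate}[(i)]
\item If $V=0$ and $\mu\geq0$, then almost surely \eqref{nls} has a global solution, and there is $u_+\in\HH^{-1/2}$ such that
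\[
\lim_{t\to+\infty}\Norm{\jap x\big(e^{-it\Delta}u(t)-u_+\big)}_{L^2}=0 .
\]
\item If $V$ is arbitrary, $\mu>0$ and $\nu=0$, then almost surely \eqref{nls} has a global solution, and there are $T>0$ and a free wave $w=e^{it\Delta}\Phi$ such that
\[
\sup_{t\geq T}\Big(t^{3/2}\norm{w(t)}_{W^{1,\infty}}+\norm{u(t)-w(t)}_{\HH^1}\Big)<\infty .
\]
\end{enumerate}
\end{theorem}

In particular, the defocusing cubic equation scatters almost surely for all $s>-1/2$, and the defocusing energy-critical equation does so for all $s>-1/4$.

We turn to solitary waves. Call a bounded set $\mathcal O\subset\HH^1$ \emph{variationally stable} if for every $\delta>0$ there is $\delta'>0$ with the following property. Any continuous path in $\HH^1$ that starts within $\delta'$ of $\mathcal O$, and along which $\mathcal M$ and $\mathcal E$ stay within $\delta'$ of their initial values, stays within $\delta$ of $\mathcal O$. This is the property established by the energy methods of \cite{CL,GSS}.

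\begin{theorem}[Stability of solitary waves]\label{thm-stab}
Assume \eqref{range}. Let $\mathcal O$ be variationally stable and $0<\delta<1$. There is $\delta'>0$ such that the following holds for every $\psi_0\in\mathcal S$ with $\dist_{\HH^1}(\psi_0,\mathcal O)\le\delta'$. There are $T>0$ and events $\Omega_\epsilon$, with
\begin{equation}\label{proba}
\mathbf P(\Omega\setminus\Omega_\epsilon)\le C_q\,\epsilon^q\qquad\text{for every }q<\infty,
\end{equation}
on which \eqref{nls} has a global solution and
\[
\sup_{t\geq0}\ \dist_{\HH^{-1/2}}(u(t),\mathcal O)\le\delta .
\]
Moreover, on $\Omega_\epsilon$ there is a free wave $w$ such that, for all $t\geq T$,
\[
\norm{w(t)}_{W^{1,\infty}}\le\delta\,t^{-3/2},\qquad \dist_{\HH^1}(u(t)-w(t),\mathcal O)\le\delta .
\]
\end{theorem}

\begin{remark}
Here are two families to which the theorem applies. Both consist of Schwartz functions.

(a) Let $\mu=1$, $\nu=0$, and suppose that $H=-\Delta+V$ has a lowest eigenvalue $e_0<0$. For \emph{every} $E\in(e_0,0)$, the minimizers of $\mathcal E-\frac E2\mathcal M$ are the nonlinear ground states of frequency $E$. This functional is coercive, and its only nonconvex term is weakly continuous. Hence minimizing sequences are precompact, and the set of minimizers is variationally stable. Further eigenvalues and resonances of $H$ are allowed.

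(b) Let $V=0$, $\mu=-1$, $\nu=1$. For large mass, the energy minimizers at fixed mass form a variationally stable set of solitons \cite{CL,KOPV,CS}.
\end{remark}

The last result is set in the framework of \cite{Camps,GNT}. We write $Q[z]$ and $E[z]$ for the small nonlinear ground states and their frequencies (see Section~\ref{sec-gs}).

\begin{theorem}[Asymptotic stability of small ground states]\label{thm-as}
Let $\nu=0$ and $s>-1/2$. Assume that $H$ has exactly one eigenvalue, that it is negative and simple, and that zero is not a resonance. If $\psi_0\in\mathcal S$ is small enough in $\HH^1$, there are events $\Omega_\epsilon$ satisfying \eqref{proba} on which \eqref{nls} has a global solution. Moreover, there are $T>0$, a function $z:[T,\infty)\to\C$, a number $z_+\in\C$ and $u_+\in\HH^{-1/2}$ such that, as $t\to+\infty$,
\[
z(t)\exp\Big(i\int_T^tE[z(t')]dt'\Big)\to z_+,\qquad
\Norm{u(t)-Q[z(t)]-e^{it\Delta}u_+}_{\HH^1}\to0 .
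\]
\end{theorem}

\begin{remark}
Condition \eqref{range} is the subcritical range for the probabilistic scaling of Deng, Nahmod and Yue \cite{DNY}. Its meaning here is simple. For the field \eqref{model} with $s<0$,
\[
\E|e^{it\Delta}\eta(x)|^2=\sum_k\jap k^{-3-2s}|e^{it\Delta}\chi(x-2kt)|^2\gtrsim t^{2s}
\]
for small $t$, wherever $\chi(x)\neq0$. The nonlinear phase $\int_0t^{(p-1)s}dt$ is finite exactly under \eqref{range}. We do not prove ill-posedness when \eqref{range} fails.
\end{remark}

\begin{remark}
The results have the following limitations. The class \eqref{eta} is narrower than the class of Wiener randomizations of arbitrary $\HH^s$ functions, and both the spatial localization and the uniform bound in $k$ are used in an essential way. Our theorems therefore do not contain the earlier results for general profiles. We only treat polynomial nonlinearities. Theorem~\ref{thm-large}(ii) does not identify the limit of the finite energy part, a question which already arises for data in $\HH^1$ \cite{Tao}.
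\end{remark}

\subsection{Background}

\subsubsection{Probabilistic Cauchy theory}
The subject goes back to Bourgain \cite{Bourgain}. For the cubic equation on $\R^3$ with Wiener randomized data, B\'enyi, Oh and Pocovnicu \cite{BOP1} proved local well-posedness and small data scattering for $s>1/4$. Higher order expansions \cite{BOP2,CFU} lowered this to $s>0$, and Pocovnicu and Wang \cite{PW} developed a local theory in $L^q$ spaces. On the torus, \cite{DNY} gives a local theory in the subcritical range by means of random tensors.

Large data are much less understood. For the defocusing cubic equation on $\R^3$, Camps \cite{Camps2} and Shen, Soffer and Wu \cite{SSW1} proved almost sure scattering for radial profiles with $s>3/7$. Su and Zhao \cite{SZ} recently obtained deterministic scattering for $s>1/2$. For the energy-critical equation in dimension four, see \cite{KMV,DLM,Spitz}. In \cite{SSW2}, arbitrary regularity is reached for energy-critical equations by shrinking the frequency cubes, which gives the free wave as many derivatives in $L^q$ as one needs. No such gain is available for \eqref{eta}. Random Hermite series, combined with the lens transform, give global results in $L^2$ or above \cite{PRT}, and just below $L^2$ in one-dimensional or radial settings \cite{BT,Latocca}. We know of no earlier large data result on $\R^3$ that covers the range \eqref{range}.

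\subsubsection{Solitary waves below the energy space}
The classical stability theory \cite{CL,GSS} rests on the conservation of energy, and the asymptotic stability theorem of Gustafson, Nakanishi and Tsai \cite{GNT} is also set in $\HH^1$. Below $\HH^1$, the almost conservation method gives polynomial bounds on a possible instability \cite{CKSTT1}. For the one-dimensional cubic equation, complete integrability gives stability even in negative Sobolev spaces \cite{KT}.

Under random perturbations, Kenig and Mendelson \cite{KM} treated the soliton of the energy-critical wave equation, and Camps \cite{Camps} treated the small ground states of \eqref{nls}. Both arguments use spectral information on a linearized operator. It is pointed out in \cite{Camps} that large solitons of Schr\"odinger equations fall outside that scheme. Theorem~\ref{thm-stab} never linearizes around the soliton.

\subsection{Organization of the paper}

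\subsubsection{An algebra of random fields}
Near $t=0$ the free wave has size $t^s$, so each Picard iteration should gain a factor $t^{1+(p-1)s}$. The difficulty is to show that the iterates remain as evenly spread in space as the Gaussian field itself.

In Section~\ref{sec-alg} we measure a random field by the operator norms of its derivatives with respect to the $g_k$. These norms are well behaved under products and under the free flow. The Gaussian Poincar\'e inequality converts them into pointwise bounds, provided that the part of the field generated by the modes $|k|\le L$ is smooth at scale $1/L$. This smoothness comes from the vector fields \eqref{Z}, which translate the field and undo the translation of the higher modes by rotating their phases.

High order Picard expansions were used in \cite{BOP2,CFU}. The idea of replacing diagrams by a Poincar\'e inequality comes from the theory of singular stochastic equations \cite{LOTT}.

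\subsubsection{The initial layer}
In Section~\ref{sec-local} we iterate until the error vanishes to high order at $t=0$ and has finite energy. A deterministic contraction then gives the solution up to a time $T$. By then the high frequencies have traveled far away, and they form a free wave which decays like $t^{-3/2}$ in $W^{1,\infty}$.

\subsubsection{Global arguments}
After time $T$, the rest of the solution solves \eqref{nls} in $\HH^1$ with an integrable forcing term. Section~\ref{sec-global} proves Theorem~\ref{thm-large} by energy estimates for this part, in the spirit of Burq and Tzvetkov \cite{BTz}, and by the pseudo-conformal law of Ginibre and Velo \cite{GV}. Section~\ref{sec-stab} proves Theorems~\ref{thm-stab} and~\ref{thm-as}.

\medskip
\noindent\textbf{Notations.}
Sobolev spaces are written $\HH^s$, and $(f\mid g)=\int f\overline g$. The letter $L$ ranges over $\{1,2,4,\dots\}$. We use the vector field
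\[
J=J_t=x+2it\nabla=e^{it\Delta}xe^{-it\Delta}=2it\,e^{i|x|^2/4t}\,\nabla\,e^{-i|x|^2/4t}.
\]
The pseudo-conformal transform $\widetilde u(\tau,y)$ of $u(t,x)$, $t>0$, is defined by
\begin{equation}\label{pc}
u(t,x)=t^{-3/2}e^{i|x|^2/4t}\,\widetilde u(-1/t,x/t).
\end{equation}
It preserves $L^2$ norms, maps free waves to free waves, and satisfies $\widetilde{Ju}=2i\nabla\widetilde u$. We fix $\gamma$ and $s_0$ with
\[
-\frac1{p-1}<-\gamma<s_0<\min(s,0),
\]
and we set
\[
\sigma=\tfrac32+s_0\in(1,\tfrac32),\qquad \kappa=1-(p-1)\gamma>0 .
\]
Moments $L^q_\omega=L^q(\Omega)$ are taken with $q\geq4/(\gamma+s_0)$. Then $q>4$, $s_0-3/q>-\gamma$ and $(\sigma-1)q>3$. Implicit constants never depend on $N$, $L$ or $\epsilon$.

\section{An algebra of localized random fields}\label{sec-alg}

\subsection{Vector fields and seminorms}
Let $\mathcal P$ be the space of polynomials in a real variable $\zeta$ and in finitely many of the $g_k,\overline{g_k}$, with coefficients in $\mathcal S(\R^3)$, which are odd under $(\zeta,g)\mapsto(-\zeta,-g)$. The variable $\zeta$ carries the deterministic part of the datum,
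\[
\Phi_0=\zeta\psi_0+\epsilon\eta_N\in\mathcal P,
\]
and it will eventually be set to $1$. All estimates in this section are uniform for $|\zeta|\le1$.

We split $\Z^3$ into the blocks $B_1=\{|k|\le1\}$ and $B_L=\{L/2<|k|\le L\}$ for $L\geq2$. Let $D_L\Phi$ be the differential of $\Phi$ with respect to $(g_k)_{k\in B_L}$, and also with respect to $\zeta$ when $L=1$. It is a real-linear map from a Euclidean space to $L^2(\R^3)$, and $\norm{D_L\Phi}_{op}$ denotes its operator norm.

Let $\partial_{\theta_k}$ be the generator of the rotation $g_k\mapsto e^{i\theta}g_k$. For $j=1,2,3$, define
\begin{equation}\label{Z}
Z_{L,j}=L^{-1}\Big(\partial_{x_j}-\sum_{|k|>L}k_j\,\partial_{\theta_k}\Big).
\end{equation}
These operators are derivations. They preserve $\mathcal P$, and they commute with complex conjugation and with $e^{it\Delta}$. A \emph{word} $Z$ of length $|Z|$ is a composition of $|Z|$ operators, each of which is either a multiplication by some $x_j$ or some $Z_{L,j}$. The values of $L$ in a word need not be equal.

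\begin{definition}
For $\Phi\in\mathcal P$ we set
\[
[\Phi]_{m,q}=\sup_{|\zeta|\le1}\ \sup_{|Z|\le m}\ \sup_L\ L^\sigma\,\Norm{\,\norm{D_L(Z\Phi)}_{op}}_{L^q_\omega}.
\]
\end{definition}

\begin{lemma}\label{lem-data}
For all $m,q$ and $N'>N\geq1$,
\[
[\zeta\psi_0]_{m,q}+[\eta_N]_{m,q}\lesssim1,\qquad[\eta_{N'}-\eta_N]_{m,q}\lesssim N^{s_0-s}.
\]
\end{lemma}

\begin{proof}
The bound for $\zeta\psi_0$ is clear. Applied to $g_ke^{ik\cdot x}\varphi_k$, the operator $Z_{L,j}$ replaces $\varphi_k$ by $L^{-1}(\partial_j+ik_j\mathbf 1_{|k|\le L})\varphi_k$. Hence $Z\eta_N=\sum_{|k|\le N}g_ke^{ik\cdot x}\varphi_k^Z$, where the $\varphi^Z_k$ obey \eqref{eta} uniformly over words of length at most $m$. For $k,l\in B_L$, integration by parts gives
\[
|(e^{ik\cdot x}\varphi^Z_k\mid e^{il\cdot x}\varphi^Z_l)|\lesssim L^{-3-2s}\jap{k-l}^{-4}.
\]
By Schur's test, $\norm{D_L(Z\eta_N)}_{op}\lesssim L^{-3/2-s}=L^{-\sigma}L^{s_0-s}$. The same bound holds for $\eta_{N'}-\eta_N$, to which only the blocks with $L>N$ contribute.
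\end{proof}

\subsection{Pointwise estimates}
Let $\E_L$ denote integration in the variables $g_k$ with $|k|>L$. Set $d_1=\E_1$, and $d_L=\E_L-\E_{L/2}$ for $L\geq2$. Every $\Phi\in\mathcal P$ is the finite sum $\sum_Ld_L\Phi$.

We use Pisier's form of the Gaussian Poincar\'e inequality \cite{Pisier}. If $f$ is a polynomial function of a standard Gaussian vector, then
\begin{equation}\label{poincare}
\norm{f-\E f}_{L^q}\le C_q\norm{\,|\nabla f|\,}_{L^q},
\end{equation}
with $C_q$ independent of the dimension.

\begin{lemma}\label{lem-mart}
Let $A$ be a composition of at most four operators of the form $x_j$ or $L^{-1}\partial_{x_j}$. For $\Phi\in\mathcal P$ and deterministic $\phi\in L^2(\R^3)$,
\begin{equation}\label{flat}
\Norm{(A\,d_L\Phi\mid\phi)}_{L^q_\omega}\lesssim L^{-\sigma}[\Phi]_{4,q}\norm\phi_{L^2}.
\end{equation}
\end{lemma}

\begin{proof}
The law of $g_k$ is rotation invariant, so $d_L\partial_{\theta_k}=0$ for $|k|>L$. Therefore
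\[
L^{-1}\partial_{x_j}d_L=d_LZ_{L,j},\qquad x_jd_L=d_Lx_j .
\]
It follows that $Ad_L\Phi=d_L(Z\Phi)$ for a word $Z$ of length at most $4$. Put $f=(Z\Phi\mid\phi)$. Its gradient in the variables of the block $B_L$ has length $\lesssim\norm{D_L(Z\Phi)}_{op}\norm\phi_{L^2}$.

Let $\E^{(L)}$ denote integration in $(g_k)_{k\in B_L}$. For $L\geq2$ we have $d_Lf=\E_L(f-\E^{(L)}f)$. Then \eqref{flat} follows from Jensen's inequality and from \eqref{poincare}, applied with the other variables fixed.

For $L=1$ there is the additional term $\E f$. Since $f$ is odd, $\E f$ vanishes at $\zeta=0$. Hence $|\E f|\le\sup_{|\zeta|\le1}\E|\partial_\zeta f|$, which obeys the required bound.
\end{proof}

\begin{proposition}\label{prop-point}
For $\Phi\in\mathcal P$, $t>0$ and $x,\xi\in\R^3$,
\begin{align}
\norm{e^{it\Delta}\Phi(x)}_{L^q_\omega}&\lesssim t^{s_0}(1+t+|x|)^{-\sigma}[\Phi]_{4,q},\label{point}\\
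\norm{\widehat\Phi(\xi)}_{L^q_\omega}&\lesssim\jap\xi^{-\sigma}[\Phi]_{4,q}.\label{fourier}
\end{align}
\end{proposition}

\begin{proof}
Normalize $[\Phi]_{4,q}=1$. Let $\Theta=Ad_L\Phi$, where $A$ has at most two factors, and let $K=e^{-it\Delta}\delta_x$. We can write $e^{it\Delta}\Theta(x)$ in two ways:
\[
\big((1-L^{-2}\Delta)\Theta\mid(1-L^{-2}\Delta)^{-1}K\big)\qquad\text{and}\qquad\big(\jap\cdot^2\Theta\mid\jap\cdot^{-2}K\big).
\]
The first test function has $L^2$ norm $CL^{3/2}$ by Plancherel's formula. The second has norm $Ct^{-3/2}$, because $|K|=(4\pi t)^{-3/2}$. Lemma~\ref{lem-mart} thus gives
\[
\norm{e^{it\Delta}\Theta(x)}_{L^q_\omega}\lesssim L^{-s_0}\jap{Lt}^{-3/2}.
\]
Next, $x_je^{it\Delta}=e^{it\Delta}(x_j-2it\partial_{x_j})$. So $\jap x^2e^{it\Delta}d_L\Phi$ is a combination of such terms $e^{it\Delta}\Theta$, with coefficients $O(\jap{Lt}^2)$. Writing $\lambda=Lt$, we obtain
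\[
\norm{e^{it\Delta}d_L\Phi(x)}_{L^q_\omega}\lesssim t^{s_0}\,\lambda^{-s_0}\jap\lambda^{-3/2}\min\big(1,\jap\lambda^2\jap x^{-2}\big).
\]
We sum over $L$, so that $\lambda\geq t$ runs over a dyadic sequence. The terms with $\lambda\le1$ occur only when $t\le1$. They contribute $O(t^{s_0}\jap x^{-2})$, since $s_0<0$. The remaining terms contribute at most
\[
Ct^{s_0}\sum_{\lambda\geq\max(1,t)}\lambda^{-\sigma}\min(1,\lambda^2\jap x^{-2})\lesssim t^{s_0}(1+t+|x|)^{-\sigma},
\]
since $0<\sigma<2$. This proves \eqref{point}.

For \eqref{fourier}, apply \eqref{flat} to $\jap x^2(1-L^{-2}\Delta)d_L\Phi$ and $\phi=\jap x^{-2}e^{ix\cdot\xi}$. This gives $\norm{\widehat{d_L\Phi}(\xi)}_{L^q_\omega}\lesssim L^{-\sigma}\jap{\xi/L}^{-2}$, and we sum over $L$.
\end{proof}

We need two supremum norms. For $0<t\le1$ and a function $U$ on $\R^3$, let
\[
|U|_t=\sum_{|\alpha|\le2}\norm{\jap xJ_t^\alpha U}_{L^\infty}.
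\]
For $0<T\le1$ and $w=e^{it\Delta}\Phi$, let
\[
\norm\Phi_{\out,T}=\sup_{-1/T\le\tau<0}\ \sum_{|\alpha|\le2}\norm{\jap y\partial_y^\alpha\widetilde w(\tau)}_{L^\infty}.
\]
From $2it\nabla=J_t-x$ and from \eqref{pc} we get
\begin{gather}
t\norm{\nabla U}_{L^\infty}\lesssim|U|_t,\label{grad}\\
t^{3/2}\norm{w(t)}_{W^{1,\infty}}+t^{3/4}\norm{w(t)}_{L^4}\lesssim_T\norm\Phi_{\out,T}\qquad(t\geq T).\label{decay}
\end{gather}

\begin{corollary}\label{cor-sup}
For $\Phi\in\mathcal P$ and $0<t,T\le1$,
\[
t^\gamma\Norm{\,|e^{it\Delta}\Phi|_t}_{L^q_\omega}+\Norm{\,\norm\Phi_{\HH^{-1/2}}}_{L^q_\omega}\lesssim[\Phi]_{8,q},\qquad
\Norm{\,\norm\Phi_{\out,T}}_{L^q_\omega}\lesssim_T[\Phi]_{8,q}.
\]
\end{corollary}

\begin{proof}
Recall that $J_t^\alpha e^{it\Delta}\Phi=e^{it\Delta}(x^\alpha\Phi)$. For $|\alpha|\le2$, put $f=\jap xe^{-i|x|^2/4t}e^{it\Delta}(x^\alpha\Phi)$. By \eqref{point}, both $f(x)$ and $t\nabla f(x)$ have $L^q_\omega$ norm $\lesssim t^{s_0}\jap x^{1-\sigma}[\Phi]_{7,q}$. The weight $\jap x^{1-\sigma}$ belongs to $L^q(\R^3)$. The first bound now follows from Fubini's theorem and the Sobolev inequality
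\[
\norm f_{L^\infty}\lesssim t^{-3/q}\big(\norm f_{L^q}+t\norm{\nabla f}_{L^q}\big).
\]
The $\HH^{-1/2}$ bound follows from \eqref{fourier} and Minkowski's inequality, since $1+2\sigma>3$.

Finally, \eqref{point} gives $\norm{\widetilde w(\tau,y)}_{L^q_\omega}\lesssim\jap y^{-\sigma}[\Phi]_{4,q}$. The $y$-derivatives of $\widetilde w$ are multiples of the transforms of $e^{it\Delta}(x^\alpha\Phi)$, and $\partial_\tau\widetilde w=i\Delta\widetilde w$. We conclude by applying the embedding $W^{1,q}\subset L^\infty$ on $(-1/T,0)\times\R^3$ to $\jap y\partial_y^\alpha\widetilde w$.
\end{proof}

\subsection{Nonlinear estimates}
The map $\mathcal N_t(\Phi)=e^{-it\Delta}F(e^{it\Delta}\Phi)$ sends $\mathcal P$ to itself.

\begin{proposition}\label{prop-nl}
Let $m'=m+8$ and $q'=pq$. For $0<t\le1$ and $\Phi,\Phi'\in\mathcal P$,
\[
[\mathcal N_t(\Phi)-\mathcal N_t(\Phi')]_{m,q}\lesssim t^{\kappa-1}\big(1+[\Phi]_{m',q'}+[\Phi']_{m',q'}\big)^{p-1}[\Phi-\Phi']_{m',q'} .
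\]
\end{proposition}

\begin{proof}
Let $U_l=e^{it\Delta}\Phi_l$, and consider the trilinear term
\[
\mathcal T(\Phi_1,\Phi_2,\Phi_3)=e^{-it\Delta}(U_1\overline{U_2}U_3).
\]
We have the identity
\[
J(U_1\overline{U_2}U_3)=(JU_1)\overline{U_2}U_3-U_1\overline{(JU_2)}U_3+U_1\overline{U_2}(JU_3).
\]
Thus multiplication by $x_j$ acts on $\mathcal T$ by the Leibniz rule, up to signs. The operators $Z_{L,j}$ act by the Leibniz rule as well. Consequently, for $|Z|\le m$, $Z\mathcal T(\Phi_1,\Phi_2,\Phi_3)$ is a sum of $3^{|Z|}$ terms $\pm\mathcal T(Z_1\Phi_1,Z_2\Phi_2,Z_3\Phi_3)$ with $|Z_l|\le m$.

We now apply $D_L$. Since $e^{it\Delta}$ is unitary, each of these terms satisfies
\[
\norm{D_L\mathcal T(Z_1\Phi_1,Z_2\Phi_2,Z_3\Phi_3)}_{op}\le\sum_{l}\norm{D_L(Z_l\Phi_l)}_{op}\prod_{l'\neq l}\norm{e^{it\Delta}Z_{l'}\Phi_{l'}}_{L^\infty}.
\]
H\"older's inequality on $\Omega$ and Corollary~\ref{cor-sup} yield
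\[
[\mathcal T(\Phi_1,\Phi_2,\Phi_3)]_{m,q}\lesssim t^{-2\gamma}\prod_l[\Phi_l]_{m',q'}.
\]
The quintic term is treated in the same way, and gives the factor $t^{-4\gamma}$.

For the potential, $J_j$ and $Z_{L,j}$ commute with $V$ up to the terms $2it\,\partial_jV$ and $L^{-1}\partial_jV$. Hence $[e^{-it\Delta}Ve^{it\Delta}\Phi]_{m,q}\lesssim[\Phi]_{m,q}$. The proposition follows by multilinearity.
\end{proof}

\section{Crossing the initial layer}\label{sec-local}

\subsection{Picard iterates}
For $0\le t\le1$, define elements of $\mathcal P$ by $\Phi_0(t)=\Phi_0$ and
\[
\Phi_{j+1}(t)=\Phi_0-i\int_0^t\mathcal N_{t'}(\Phi_j(t'))\,dt',\qquad W_j(t)=e^{it\Delta}\Phi_j(t).
\]
We compare two initial data $\Phi_0$ and $\Phi_0'$, and mark with a prime the objects attached to the second one. There are two cases of interest:
\begin{itemize}
\item the truncations at $N$ and at $N'>N$, with $\rho=N^{s_0-s}$;
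\item the amplitudes $\epsilon$ and $0$, with $\rho=\epsilon$.
\end{itemize}
In both cases Lemma~\ref{lem-data}, Proposition~\ref{prop-nl} and an induction on $j$ give, for all $j,m,q$,
\begin{equation}\label{picard}
[\Phi_j(t)]_{m,q}\lesssim1,\qquad[\Phi_{j+1}(t)-\Phi_j(t)]_{m,q}\lesssim t^{(j+1)\kappa},\qquad[\Phi_j(t)-\Phi'_j(t)]_{m,q}\lesssim\rho .
\end{equation}

From now on $\zeta=1$. Fix an integer $n$ with $n\kappa\geq8$, and set
\[
W=W_n,\qquad e=F(W_n)-F(W_{n-1}).
\]
Then $W(0)=\psi_0+\epsilon\eta_N$ and $(i\partial_t+\Delta)W=F(W)-e$. The error is measured in the norm
\[
\norm r_t=\sum_{|\alpha|\le2}\norm{J_t^\alpha r}_{L^2}+t\norm{\nabla r}_{L^2},\qquad0<t\le1 .
\]
We use \eqref{grad}, the Leibniz rule for $J$, and the fact that $\jap x^{-2}\in L^2(\R^3)$. They give
\begin{equation}\label{FW}
\norm{F(U)-F(U')}_t\lesssim(1+|U|_t+|U'|_t)^{p-1}|U-U'|_t .
\end{equation}

Fix $q_1\geq p$ with $(p-1)/q_1<\kappa$. For the pair $\Pi=(\Phi_n(\cdot),e(\cdot))$, define
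\[
\norm\Pi=\sup_{0\le t\le1}\norm{\Phi_n(t)}_{\HH^{-1/2}}+\Norm{t^\gamma|W(t)|_t}_{L^{q_1}(0,1)}+\Norm{t^{-2}\norm{e(t)}_t}_{L^{q_1}(0,1)} .
\]
We write $\Pi_N^\epsilon$ and $\Phi^\epsilon_{n,N}$ to show the dependence on $N$ and $\epsilon$. The pair $\Pi^0$, with first component $\Phi_n^0$, is deterministic and does not depend on $N$.

\begin{proposition}\label{prop-param}
For each $\epsilon$, the sequence $\Pi^\epsilon_N$ converges almost surely in the norm above to a limit $\Pi^\epsilon=(\Phi_n^\epsilon,e^\epsilon)$. For each $T\in2^{-\N}$, $\Phi^\epsilon_{n,N}(T)\to\Phi^\epsilon_n(T)$ almost surely in $\norm\cdot_{\out,T}$. Moreover, for every $q<\infty$,
\begin{equation}\label{small}
\Norm{\,\norm{\Pi^\epsilon-\Pi^0}+\norm{\Phi^\epsilon_n(T)-\Phi^0_n(T)}_{\out,T}}_{L^q_\omega}\lesssim_{q,T}\epsilon^{1/2}.
\end{equation}
\end{proposition}

\begin{proof}
We may take $q\geq q_1$. By \eqref{picard} and Corollary~\ref{cor-sup}, the $L^q_\omega$ norms of
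\[
t^\gamma|W-W'|_t\qquad\text{and}\qquad\norm{\Phi_n(T)-\Phi_n'(T)}_{\out,T}
\]
are $O(\rho)$. The same holds for $\sup_t\norm{\Phi_n-\Phi_n'}_{\HH^{-1/2}}$, by the integral formula for $\Phi_n$ and Proposition~\ref{prop-nl}.

For the error, \eqref{FW} and \eqref{picard} give the two bounds
\[
\Norm{\,\norm e_t+\norm{e'}_t}_{L^q_\omega}\lesssim t^{n\kappa-p\gamma},\qquad\Norm{\,\norm{e-e'}_t}_{L^q_\omega}\lesssim\rho\,t^{-p\gamma}.
\]
We take their geometric mean and use $p\gamma<3/2$ and $n\kappa\geq8$. This gives $\norm{\,\norm{e-e'}_t}_{L^q_\omega}\lesssim\rho^{1/2}t^2$. By Minkowski's inequality,
\[
\Norm{\,\norm{\Pi-\Pi'}}_{L^q_\omega}\lesssim\rho^{1/2}.
\]
Thus $\Pi^\epsilon_N$ and $\Phi^\epsilon_{n,N}(T)$ converge in every $L^q_\omega$, at the rate $N^{(s_0-s)/2}$. Markov's inequality with large $q$ and the Borel--Cantelli lemma give almost sure convergence. The case $\rho=\epsilon$ gives \eqref{small}.
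\end{proof}

\subsection{The remainder}
We look for the solution in the form $W+r$, where
\begin{equation}\label{req}
r(t)=-i\int_0^te^{i(t-t')\Delta}\big(F(W+r)-F(W)+e\big)(t')\,dt' .
\end{equation}

\begin{lemma}\label{lem-rem}
For every $K$ there is $T\in2^{-\N}$ such that, whenever $\norm\Pi\le K$, equation \eqref{req} has a unique solution in the ball
\[
\norm r_*:=\sup_{0<t\le T}t^{-2}\norm{r(t)}_t\le1 .
\]
This solution belongs to $C([0,T];\HH^1)$, is bounded on $[0,T]\times\R^3$, and is a Lipschitz function of $\Pi$ in the norm $\norm\cdot_*$.
\end{lemma}

\begin{proof}
For $t'\le t$ we have $\norm{e^{i(t-t')\Delta}f}_t\le(t/t')\norm f_{t'}$. So the Duhamel integral of $f$ has $\norm\cdot_*$ norm at most $\int_0^Tt^{-2}\norm{f(t)}_t\,dt$.

After multiplication by $e^{-i|x|^2/4t}$, the first part of $\norm r_t$ is the $\HH^2$ norm at spatial scale $t$. This space is an algebra with constant $Ct^{-3/2}$, and $\norm r_{L^\infty}\lesssim t^{-3/2}\norm r_t$. Multiplication by $e^{-i|x|^2/4t}W$ is bounded on it with norm $\lesssim|W|_t$. In the ball we have $t^{-3/2}\norm r_t\le1$. We use the gauge invariance of $F$, and \eqref{grad} for the term $t\nabla$, to obtain
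\[
\norm{F(W+r)-F(W+r')}_t\lesssim(1+|W|_t)^{p-1}\norm{r-r'}_t
\]
for $r,r'$ in the ball. Similarly, replacing $W$ by $W'$ changes $F(W+r)-F(W)$ by at most
\[
C(1+|W|_t+|W'|_t)^{p-2}|W-W'|_t\norm r_t
\]
in the norm $\norm\cdot_t$.

By H\"older's inequality and the choice of $q_1$, there is $c>0$ such that
\[
\int_0^T\big((1+|W|_t)^{p-1}+t^{-2}\norm e_t\big)dt\le C(K)T^c .
\]
For small $T$, the right-hand side of \eqref{req} is therefore a contraction of the ball, and it is Lipschitz in $\Pi$. Finally, $\norm r_{\HH^1}\lesssim t^{-1}\norm r_t\le t$.
\end{proof}

We can now describe the solution at the end of the initial layer. When the datum is a Schwartz function, $W+r$ is a bounded $\HH^1$ solution of \eqref{nls}. By uniqueness and persistence of regularity, it is the Schwartz solution. We denote by $u^0$ the solution with datum $\psi_0$.

\begin{proposition}\label{prop-exit}
\begin{enumerate}[(a)]
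\item Almost surely there is $T\in2^{-\N}$ such that $u_N$ converges to a limit $u$ in $C([0,T];\HH^{-1/2})$, and $F(u_N)\to F(u)$ in $L^1_{loc}((0,T]\times\R^3)$. Moreover,
\[
u_N(T)=e^{iT\Delta}\Phi_{n,N}^\epsilon(T)+r_N(T),
\]
where $\Phi^\epsilon_{n,N}(T)$ converges in $\HH^{-1/2}$ and in $\norm\cdot_{\out,T}$, and $r_N(T)$ converges in $\norm\cdot_T$.
\item There are deterministic $T$ and $C$, depending on $\psi_0$, with the following property. Let $0<\delta_1\le1/2$. Outside an event of probability at most $C_q(\epsilon^{1/2}/\delta_1)^q$, the conclusions of \emph{(a)} hold for this $T$, and $\Phi=\Phi_n^\epsilon(T)-\Phi_n^0(T)$ satisfies
\[
\sup_{t\le T}\norm{u-u^0}_{\HH^{-1/2}}+\norm\Phi_{\HH^{-1/2}}+\norm\Phi_{\out,T}+\Norm{u(T)-e^{iT\Delta}\Phi-u^0(T)}_{\HH^1}\le C\delta_1 .
\]
\end{enumerate}
\end{proposition}

\begin{proof}
For (a), apply Lemma~\ref{lem-rem} with $K=\sup_N\norm{\Pi^\epsilon_N}$, which is almost surely finite by Proposition~\ref{prop-param}. The nonlinear terms converge because $q_1\geq p$.

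For (b), take $K=\norm{\Pi^0}+1$. Consider the event on which the random variable in \eqref{small} is at most $\delta_1$. Its complement has the stated probability by Markov's inequality. On this event $\norm{\Pi_N^\epsilon}\le K$ for large $N$, and the remainders attached to $\Pi^\epsilon$ and $\Pi^0$ satisfy $\norm{r^\epsilon-r^0}_*\lesssim\delta_1$. It remains to note that
\[
u(T)-e^{iT\Delta}\Phi-u^0(T)=r^\epsilon(T)-r^0(T).\qedhere
\]
\end{proof}

\section{Probabilistic global existence and scattering for large data}\label{sec-global}

\subsection{The forced equation}
Let $S(I)=C(I;\HH^1)\cap L^2(I;W^{1,6})$. By interpolation and Sobolev embedding, the $S(I)$ norm controls those of
\[
Y(I)=L^{10}(I;W^{1,30/13})\subset L^{10}_{t,x}\qquad\text{and}\qquad L^{7/2}(I;L^\infty).
\]
We use the endpoint Strichartz estimates \cite{KeelTao}. We also use the theorem of Colliander, Keel, Staffilani, Takaoka and Tao \cite{CKSTT2} in the following form. The solutions of $i\partial_tv+\Delta v=|v|^4v$ with data in $\HH^1$ are global, and
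\[
\norm v_{S(\R)}\le C(\norm{v(0)}_{\HH^1})\norm{v(0)}_{\HH^1},
\]
where $C(\cdot)$ is nondecreasing. The next lemma is the perturbation argument of \cite{TVZ}.

\begin{lemma}\label{lem-forced}
For every $\Lambda$ there are $\theta,C>0$ with the following property. Let $I=[t_0,t_1]$ have length at most $\theta$. Let $a,c$ be real functions on $I$ with $c\geq0$, and assume that
\[
\norm a_{W^{1,\infty}(I)}+\norm c_{W^{1,\infty}(I)}+\norm w_{L^\infty(I;W^{1,\infty}\cap L^4)}+\norm{v_0}_{\HH^1}\le\Lambda .
\]
Then the equation
\[
i\partial_tv+\Delta v=V(v+w)+a|v+w|^2(v+w)+c|v+w|^4(v+w),\qquad v(t_0)=v_0,
\]
has a unique solution in $S(I)$. It satisfies $\norm v_{S(I)}\le C$, and it is a Lipschitz function of $(v_0,w)$ in the norms above.
\end{lemma}

\begin{proof}
Write the right-hand side as $c(t_0)|v|^4v+\mathcal R$. H\"older's inequality gives
\begin{equation}\label{quint}
\norm{v_1v_2v_3v_4v_5}_{L^2W^{1,6/5}}\lesssim\prod_l\norm{v_l}_Y .
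\end{equation}
Apart from $(c-c(t_0))|v|^4v$, the term $\mathcal R$ consists of monomials of degree $j\le4$ in $v$. For $j\geq1$, their $\HH^1$ norm is $\lesssim_\Lambda\norm v_{L^\infty}^{j-1}\norm v_{\HH^1}$. For $j=0$ it is bounded, because $w\in L^4\cap W^{1,\infty}$. Hence, on bounded subsets of $S(I)$, the map $v\mapsto\mathcal R$ is bounded and Lipschitz into $L^1\HH^1+L^2W^{1,6/5}$, with constants $O(\theta^{1/7})$.

Let $v^\flat$ solve $i\partial_tv^\flat+\Delta v^\flat=c(t_0)|v^\flat|^4v^\flat$ with $v^\flat(t_0)=v_0$. We have $\norm{v^\flat}_{S(\R)}\le C(\Lambda)$. This follows from \cite{CKSTT2} applied to $c(t_0)^{1/4}v^\flat$, or from the Strichartz estimates if $c(t_0)=0$. Split $I$ into $O_\Lambda(1)$ intervals on which $\norm{v^\flat}_Y$ is smaller than a suitable constant depending on $\Lambda$.

On each of these intervals, \eqref{quint} and the Strichartz estimates show that the equation for $v-v^\flat$ is a contraction in a small ball of $S$. The radius of this ball can be taken to be a fixed multiple of $\theta^{1/7}$ plus the $\HH^1$ norm of $v-v^\flat$ at the left endpoint. For small $\theta$ the radius remains small through all the intervals. The same estimates give uniqueness and the Lipschitz dependence.
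\end{proof}

\subsection{Proof of Theorem~\ref{thm-large}}
Fix a point of $\Omega$ and a time $T$ as in Proposition~\ref{prop-exit}(a). For $t\geq T$, set
\[
w_N=e^{it\Delta}\Phi^1_{n,N}(T),\qquad v_N=u_N-w_N,
\]
so that $v_N(T)=r_N(T)$. In both cases of the theorem, $u_N$ is a global Schwartz solution, by Lemma~\ref{lem-forced} with $w=0$ and the conservation laws. We prove bounds that are uniform in $N$, and we drop the index $N$ in the computations.

\medskip
\noindent\textbf{Scattering without potential.}
In case (i), the transform \eqref{pc} gives
\[
i\partial_\tau\widetilde v+\Delta\widetilde v=\widetilde G:=a|\widetilde u|^2\widetilde u+c|\widetilde u|^4\widetilde u,\qquad
\widetilde u=\widetilde v+\widetilde w,\quad a=\mu|\tau|,\quad c=\nu\tau^4,
\]
on $[-1/T,0)$. The data $\widetilde v_N(-1/T)$ converge in $\HH^1$. Define
\[
\mathcal K=1+\tfrac12\norm{\widetilde v}_{\HH^1}^2+\tfrac a4\norm{\widetilde u}_{L^4}^4+\tfrac c6\norm{\widetilde u}_{L^6}^6 .
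\]
The coefficients $a$ and $c$ are nonincreasing, $\partial_\tau\widetilde w=i\Delta\widetilde w$, and $\widetilde G\,\overline{\widetilde u}$ is real. Hence
\[
\frac{d\mathcal K}{d\tau}\le\Re(\widetilde G\mid i\Delta\widetilde w)-\Im(\widetilde G\mid\widetilde w).
\]
Since $|\widetilde w|+|\Delta\widetilde w|\lesssim\jap y^{-1}\in L^4\cap L^6$, the right-hand side is
\[
\lesssim a\norm{\widetilde u}_{L^4}^3+c\norm{\widetilde u}_{L^6}^5\lesssim\mathcal K .
\]
By Gr\"onwall's lemma, $\widetilde v_N$ is bounded in $\HH^1$, uniformly in $N$ and $\tau$.

The functions $\widetilde w_N$ converge in $L^\infty_\tau(W^{1,\infty}\cap L^4)$. Finitely many applications of Lemma~\ref{lem-forced} show that $\widetilde v_N$ extends to $\tau=0$ and converges in $S([-1/T,0])$ to a limit $\widetilde v$. Undoing the transform, we obtain the global solution $u=w+v$.

The free wave $e^{i\tau\Delta}\widetilde v(0)$ is the transform of a free wave $e^{it\Delta}v_+$ with $\jap xv_+\in L^2$. With $\tau=-1/t$,
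\[
\Norm{\jap x(e^{-it\Delta}v(t)-v_+)}_{L^2}\lesssim\norm{\widetilde v(\tau)-e^{i\tau\Delta}\widetilde v(0)}_{\HH^1}\longrightarrow0 .
\]
This proves (i), with $u_+=\Phi^1_n(T)+v_+$.

\medskip
\noindent\textbf{Uniform bounds with a potential.}
In case (ii), write
\[
i\partial_tv=-\Delta v+R+F(w),\qquad R=F(w+v)-F(w).
\]
By \eqref{decay}, for $t\geq T$,
\begin{equation}\label{wb}
\norm w_{W^{1,\infty}}+\norm{F(w)}_{\HH^1\cap L^\infty}\lesssim t^{-3/2}.
\end{equation}
We use the relative energy
\[
\mathcal E_w=\int\frac12|\nabla v|^2+\frac12V|v|^2+\frac\mu4\Big(|w+v|^4-|w|^4-4|w|^2\Re(\overline wv)\Big)dx .
\]
Its gradient with respect to $v$ is $-\Delta v+R$. Its gradient with respect to $w$ is
\[
R_2=\mu\big(|v|^2v+2|v|^2w+v^2\overline w\big).
\]
Therefore
\[
\frac{d\mathcal E_w}{dt}=\Re\big(-\Delta v+R\mid-iF(w)\big)+\Re(R_2\mid i\Delta w),\qquad
\frac12\frac d{dt}\norm v_{L^2}^2=\Im\big(R+F(w)\mid v\big).
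\]
For a large constant $C$,
\[
\mathcal K:=1+\mathcal E_w+C\norm v_{L^2}^2\ \gtrsim\ 1+\norm v_{\HH^1}^2+\norm v_{L^4}^4 .
\]
We have the pointwise bounds
\[
|R|\lesssim|v|+|v|^3,\qquad|\Im(R\overline v)|\lesssim|w|(|v|^2+|v|^3).
\]
We also have $\norm v_{L^3}^3\le\norm v_{L^2}\norm v_{L^4}^2\lesssim\mathcal K$, and
\[
\norm{\nabla R_2}_{L^1}\lesssim\norm v_{L^4}^2\norm{\nabla v}_{L^2}+\norm v_{\HH^1}^2\lesssim\mathcal K .
\]
We integrate by parts once in the two terms containing a Laplacian and use \eqref{wb}. This gives
\[
\frac{d\mathcal K}{dt}\lesssim t^{-3/2}\mathcal K .
\]
So $v_N$ is bounded in $\HH^1$, uniformly in $N$ and $t\geq T$. By Lemma~\ref{lem-forced}, $v_N$ converges in $S([T,T'])$ for every $T'$, and the limit satisfies the same bound. Together with \eqref{decay}, this proves (ii). \qed

\section{Probabilistic stability of solitary waves}\label{sec-stab}

\subsection{Proof of Theorem~\ref{thm-stab}}
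Let $\delta'$ be the constant associated with $\delta/2$ in the definition of variational stability. Let $T$ be given by Proposition~\ref{prop-exit}(b). Let $\Omega_\epsilon$ be the event of that proposition, for a small $\delta_1$ which is fixed below independently of $\epsilon$. Since $q$ is arbitrary, \eqref{proba} holds.

On $\Omega_\epsilon$, put $w=e^{it\Delta}\Phi$ and $v=u-w$. For $t\geq T$ the equation for $v$ is
\begin{equation}\label{forced}
i\partial_tv+\Delta v=F(v)+f,\qquad f=F(v+w)-F(v).
\end{equation}
Every monomial in $f$ contains a factor $w$ or $\overline w$. By \eqref{decay}, we get as in Lemma~\ref{lem-forced}
\[
\norm{f(t)}_{\HH^1}\lesssim\delta_1t^{-3/2}(1+\norm{v(t)}_{L^\infty})^3(1+\norm{v(t)}_{\HH^1}).
\]

Suppose that $v$ has been constructed up to the time $t_j=T+j\theta$, and that $\dist_{\HH^1}(v(t_l),\mathcal O)\le1$ for all $l\le j$. Since $\mathcal O$ is bounded, Lemma~\ref{lem-forced} extends $v$ up to $t_{j+1}$, with a uniform bound in each $S([t_l,t_{l+1}])$. Summing over $l$, we obtain
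\begin{equation}\label{fsmall}
\norm f_{L^1([T,t_{j+1}];\HH^1)}\le C\delta_1,
\end{equation}
with $C$ independent of $j$.

The differentials of $\mathcal M$ and $\mathcal E$ are bounded in $\HH^{-1}$ on bounded subsets of $\HH^1$. Hence
\[
\Big|\frac d{dt}\mathcal M(v)\Big|+\Big|\frac d{dt}\mathcal E(v)\Big|\lesssim\norm f_{\HH^1}.
\]
This is a direct computation for the truncated data, and it passes to the limit by Lemma~\ref{lem-forced}.

Now consider the following continuous path in $\HH^1$. It follows $u^0$ on $[0,T]$, then the segment from $u^0(T)$ to $v(T)$, and then $v$ on $[T,t_{j+1}]$. The segment has length $O(\delta_1)$. So mass and energy vary by at most $C\delta_1$ along the path, and this is less than $\delta'$ for small $\delta_1$. The path therefore stays within $\delta/2$ of $\mathcal O$. The same argument, applied to the first two pieces, gives the hypothesis for $j=0$.

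By induction, $v$ is global and $\dist_{\HH^1}(v(t),\mathcal O)\le\delta/2$ for $t\geq T$. Lemma~\ref{lem-forced} also gives the convergence of the $u_N$ on compact time intervals. The remaining bounds follow from Proposition~\ref{prop-exit}(b) and \eqref{decay}, after decreasing $\delta_1$. \qed

\subsection{Small nonlinear ground states}\label{sec-gs}
Assume the hypotheses of Theorem~\ref{thm-as}. Let $\phi_0$ be the normalized eigenfunction of $H$, and let $\mathrm P_c$ be the projection onto the continuous spectral subspace. We recall the following facts from \cite[Lemmas 2.1--2.3]{GNT}.
\begin{enumerate}[(i)]
\item For small $z\in\C\simeq\R^2$ there are $Q=Q[z]=z\phi_0+O(|z|^3)$ in $\HH^2\cap W^{1,1}$ and $E=E[z]\in\R$ such that $HQ+\mu|Q|^2Q=EQ$. One has $Q[e^{i\theta}z]=e^{i\theta}Q[z]$. The first two derivatives of $Q$ in $z$ are bounded in the same space.
\item Every small $v\in\HH^1$ can be written uniquely as $v=Q[z]+\xi$, with $z$ small and
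\begin{equation}\label{orth}
\Re(i\xi\mid\partial_{z_j}Q)=0,\qquad j=1,2 .
\end{equation}
Moreover, $|z|+\norm\xi_{\HH^1}\sim\norm v_{\HH^1}$.
\item Under \eqref{orth}, the norms of $\xi$ and $\mathrm P_c\xi$ are equivalent, both in $\HH^1$ and in $W^{1,6}$.
\end{enumerate}
In addition, $e^{-itH}\mathrm P_c$ satisfies the Strichartz estimates in $S(\R)$, for data in $\HH^1$ and sources in $L^1\HH^1+L^2W^{1,6/5}$ \cite{Yajima,KeelTao}.

\subsection{Proof of Theorem~\ref{thm-as}}
The set $\{0\}$ is variationally stable, since $\mathcal E+C\mathcal M\sim\norm\cdot_{\HH^1}^2$ near $0$. Apply Theorem~\ref{thm-stab} with a small $\delta$. By \eqref{fsmall}, after decreasing $\delta_1$, the solution $v$ of \eqref{forced} satisfies
\[
\norm v_{L^\infty([T,\infty);\HH^1)}+\norm f_{L^1([T,\infty);\HH^1)}\le2\delta .
\]
We follow the argument of \cite{GNT}, keeping track of $f$. Write $v=Q[z]+\xi$ and $m=\dot z+iEz$. Then
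\begin{equation}\label{xi}
i\partial_t\xi=H\xi+\mu(2|Q|^2\xi+Q^2\overline\xi)+F_2+f-iDQ\,m,
\end{equation}
where $DQ$ is the differential of $Q$ in $z$ and
\[
F_2=\mu(2Q|\xi|^2+\overline Q\xi^2+|\xi|^2\xi).
\]
Differentiate \eqref{orth} in time. The terms that are linear in $\xi$ and do not contain $m$ cancel. This follows by differentiating in $z$ the equation for $Q$ and the identity $DQ\,(iz)=iQ$. What remains is
\[
\Re(iDQ\,m\mid\partial_{z_j}Q)-\Re(i\xi\mid D\partial_{z_j}Q\,m)=\Re(F_2+f\mid\partial_{z_j}Q),\qquad j=1,2 .
\]
The left-hand side is a uniformly invertible linear function of $m$. Hence
\[
|m|\lesssim\norm\xi_{L^6}^2+\norm f_{L^2}.
\]
By H\"older's and Sobolev's inequalities,
\[
\Norm{\mu(2|Q|^2\xi+Q^2\overline\xi)+F_2}_{W^{1,6/5}}\lesssim\delta^2\norm\xi_{W^{1,6}} .
\]
We apply $\mathrm P_c$ to \eqref{xi} and use the Strichartz estimates. On every interval $[T,T']$, the quantity $X=\norm\xi_{L^2W^{1,6}}$ satisfies
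\[
X\lesssim\delta+\delta^2X+X^2 .
\]
A continuity argument gives $X\lesssim\delta$ on $[T,\infty)$. Consequently $m\in L^1([T,\infty))$, and $z(t)\exp(i\int_T^tE)$ converges.

Finally, \eqref{xi} shows that $(i\partial_t+\Delta)\xi$ belongs to $L^2W^{1,6/5}+L^1\HH^1$ on $[T,\infty)$. Hence $e^{-it\Delta}\xi(t)$ converges in $\HH^1$ to some $\xi_+$. The theorem follows with $u_+=\Phi+\xi_+$. \qed

\end{document}
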